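# The optimal copy complexity of stabilizer fidelity, and tolerant testing from one-sided testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Θ(ε⁻² log(1/δ)) copies of an unknown n-qubit state, pure or mixed, are necessary and sufficient to estimate its stabilizer fidelity to within ε with failure probability δ. In particular, stabilizer states can be tolerantly tested for every gap with a number of copies independent of n. We also show that any class of pure states with a one-sided tester admits fidelity estimation with polynomially more copies. This gives dimension-free estimators for fermionic and bosonic Gaussian states, and for stabilizer states over all finite abelian groups.

## 1. Introduction

Let $\mathcal C$ be a nonempty set of unit vectors in a Hilbert space $H$. For a density operator $\rho$, put
$$F_{\mathcal C}(\rho)=\sup_{\phi\in\mathcal C}\langle\phi,\rho\phi\rangle .$$
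*Tolerant testing* at thresholds $0\le a<b\le1$ means deciding, from copies of $\rho$ and with error probability at most $\delta$, whether $F_{\mathcal C}(\rho)\ge b$ or $F_{\mathcal C}(\rho)\le a$.

Throughout, $0<\delta\le1/3$, implied constants are absolute, and $P_x=|x\rangle\langle x|$.

### Previous results

For $n$-qubit stabilizer states, bounds independent of $n$ were known for restricted thresholds.

- Gross, Nezami and Walter [2] treated $b=1$.
- Grewal, Iyer, Kretschmer and Liang [3] treated $a<(4b^6-1)/3$.
- Arunachalam and Dutt [4], Bao, van Dordrecht and Helsen [5], and Mehraban and Tahmasbi [6] treated polynomially separated thresholds, $a\lesssim b^C$. They use the polynomial Freiman–Ruzsa theorem. Iyer and Liang [7] extended this to mixed inputs.

Small additive gaps are explicitly left open in [4]. For arbitrary gaps, the bounds I know of all grow with $n$. They include bounds quadratic in $n$ from shadow estimation, and the bound of Chen, Gong, Ye and Zhang [8], which contains the term $n(1/b)^{O(\log(1/b))}$.

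For Gaussian states, one-sided testers independent of the number of modes were found in 2026 [9–12]. The tolerant versions restrict the thresholds. In [10] the two distances must differ by a constant factor, and in [11] the smaller distance must be sufficiently small. For product states, Bao, Helsen and Nguyen [13] obtained an $n$-independent tester for every gap.

### New results

**Theorem 1.** Let $F$ be the stabilizer fidelity on $n$ qubits. For all $0\le a<b\le1$, tolerant testing of arbitrary mixed states is possible with
$$O\!\left(\frac{b}{(b-a)^2}\Big(\log^2\frac2b+\log\frac1\delta\Big)\right)$$
copies. Moreover, $F(\rho)$ can be estimated to within $\varepsilon$ from $O(\varepsilon^{-2}\log(1/\delta))$ copies. The estimation bound is optimal for every $n\ge1$ and $\varepsilon\le1/32$.

Theorem 1 rests on the following inequality. Here $\Pi_k$ projects onto the invariants of the stochastic orthogonal group, defined in Section 4.

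**Theorem 2.** For every $n$-qubit state $\rho$ and every $k\ge1$,
$$F(\rho)^k\le\operatorname{tr}(\Pi_k\rho^{\otimes k})\le\prod_{j=1}^{k-1}\big(F(\rho)+27\cdot2^{-j/2}\big).$$

For a general class, an *$s$-copy one-sided $\varepsilon$-tester* is an operator $0\le T\le I$ on $H^{\otimes s}$ such that, for unit vectors $\psi$,

- $\langle\psi^{\otimes s},T\psi^{\otimes s}\rangle=1$ if $\psi\in\mathcal C$;
- $\langle\psi^{\otimes s},T\psi^{\otimes s}\rangle\le1/2$ if $F_{\mathcal C}(P_\psi)\le1-\varepsilon^2$.

**Theorem 3.** Let $H$ have any dimension, and let $0<\varepsilon<1$. If $\mathcal C$ has an $s$-copy one-sided $\varepsilon$-tester, then $F_{\mathcal C}(\rho)$ can be estimated to within $3\varepsilon$, for every mixed $\rho$, from
$$O\big(s^4\varepsilon^{-6}+\varepsilon^{-2}\log(1/\delta)\big)$$
copies.

For Boolean properties, by contrast, testability does not imply tolerant testability [14].

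**Corollary 4.** The fidelity with each of the following classes can be estimated to within $\varepsilon$ from $O(\varepsilon^{-14}+\varepsilon^{-2}\log(1/\delta))$ copies:

- pure fermionic or bosonic Gaussian states;
- Slater determinants;
- bosonic coherent states;
- stabilizer states over any finite abelian group.

Indeed, each class has a one-sided tester with $s=O(\varepsilon^{-2})$, by [9, Theorem 1.1], [11, Theorem II.1] and Section 3 below.

These results concern the number of copies. The estimator in Theorem 1 uses $C(\varepsilon,\delta)\,n$ gates, but I do not claim running time polynomial in $1/\varepsilon$.

### Method

Nicola [1] identified the extremals of the uncertainty principle for the short-time Fourier transform by comparing Parseval's identity with the pointwise Cauchy–Schwarz bound. Equality forces the window to be a joint eigenvector of a full-size group of time-frequency shifts, that is, a stabilizer state.

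We use this equality case to identify the limit of a sequence of relaxations of $F(\rho)$. An expander estimate shows that consecutive relaxations differ by $O(2^{-k/2})$, uniformly in $n$. Summing these differences turns the exact equality case into Theorem 2.

For general classes, a rounding argument replaces the expander estimate. The use of a many-copy invariant projection as a tolerant tester also appears in [13].

## 2. From moment bounds to tests

Suppose $\Pi_k$, for $k\ge1$, are orthogonal projections on $H^{\otimes k}$ that fix $\phi^{\otimes k}$ for every $\phi\in\mathcal C$. Write $p_k=\operatorname{tr}(\Pi_k\rho^{\otimes k})$. The next lemma is in the spirit of the quantum OR bound [15].

**Lemma 5.** Let $0<c<b\le1$, $\Delta=b-c$ and $\kappa\ge0$. There is a test on $O(b\Delta^{-2}(\kappa+\log(1/\delta)))$ copies that accepts

- with probability at least $1-\delta$ if $F_{\mathcal C}(\rho)\ge b$;
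- with probability at most $\delta$ if $p_k\le e^\kappa c^k$ for all $k$.

*Proof.* Set
$$\beta=b-\frac\Delta2,\qquad k=\Big\lceil\frac{2b}\Delta\Big(\kappa+\log\frac2{\delta^2}\Big)\Big\rceil,\qquad t=\Big\lceil\frac{64k}\Delta\Big\rceil,\qquad\theta=\frac{\delta\beta^k}2 .$$
On $H^{\otimes t}$, let $B$ be the average, over all $k$-element sets of factors, of $\Pi_k$ acting on those factors. The accepting operator is $B(B+\theta)^{-1}$.

This operator is at most $B/\theta$, and $c/\beta\le e^{-\Delta/(2b)}$. So in the second case the acceptance probability is at most $e^\kappa c^k/\theta\le\delta$.

In the first case, choose $\phi\in\mathcal C$ with $\langle\phi,\rho\phi\rangle\ge b-\Delta/8$. Let $Z$ be the sum of $P_\phi$ over the $t$ factors. Since $\Pi_k\ge P_\phi^{\otimes k}$,
$$B\ge B_0:=\binom Zk\Big/\binom tk .$$
The function $x/(x+\theta)$ is operator monotone, so $B(B+\theta)^{-1}\ge B_0(B_0+\theta)^{-1}$.

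In the state $\rho^{\otimes t}$, the observable $Z$ is binomial. By Chernoff's bound, $Z\ge(b-\Delta/4)t$ except with probability at most $e^{-\Delta^2t/(128b)}\le\delta/2$. On that event $B_0\ge((Z-k)/t)^k\ge\beta^k$. The acceptance probability is therefore at least $(1-\delta/2)/(1+\delta/2)\ge1-\delta$. ∎

**Lemma 6.** Suppose that whenever $b-a\ge\gamma$, tolerant testing is possible with $O((b-a)^{-2}(K+\log(1/\delta)))$ copies, for every $\delta$. Then $F_{\mathcal C}$ can be estimated to within $3\gamma/2$ from $O(\gamma^{-2}(K+\log(1/\delta)))$ copies.

*Proof.* Start with the interval $[0,1]$ and test at its two trisection points. Discard the left third on acceptance and the right third on rejection. Repeat until the length is below $3\gamma$, and output the midpoint.

The $i$-th test from the end ($i=0,1,\dots$) has gap at least $(3/2)^i\gamma$. Give it error probability $2^{-i-1}\delta$. The costs then sum to the stated bound. ∎

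## 3. The equality case of the uncertainty principle

Let $A$ be a finite abelian group of order $d$. Let $W_x$, for $x\in A\times\widehat A$, be the time-frequency shifts on $\ell^2(A)$. They multiply according to the group law up to phases. They satisfy $W_xW_y=[x,y]W_yW_x$, where $[\cdot,\cdot]$ is a nondegenerate alternating bicharacter. The operators $W_x/\sqrt d$ form a Hilbert–Schmidt orthonormal basis.

For a unit vector $\psi$, put $q(x)=|\langle\psi,W_x\psi\rangle|^2$. Cauchy–Schwarz and Parseval give
$$0\le q\le1,\qquad\sum_xq(x)=d.\tag{1}$$

A *stabilizer state* is a joint unit eigenvector of $\{W_x:x\in L\}$, for a subgroup $L$ of order $d$. By (1), such a state has $q=1_L$. For $A=\mathbb Z_N$ these are the extremal windows of [1]. For $A=\mathbb Z_2^n$ they are the usual qubit stabilizer states.

The case $\gamma=0$ of the next lemma is Nicola's argument, and it is all that Theorems 1 and 2 need. For related stability results see [2, 16].

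**Lemma 7.** If $d^{-1}\sum q^2=1-\gamma$, then $\psi$ has fidelity at least $1-1000\gamma$ with some stabilizer state.

*Proof.* Assume $\gamma<1/1000$, and let $D=\{q\ge0.99\}$. Since $\sum q(1-q)=\gamma d$,
$$|D|\ge\sum_Dq\ge(1-100\gamma)d\ge0.9d.$$
The function $\sqrt{1-q(x)}=\|P_\psi-W_xP_\psi W_x^*\|$ is even and subadditive. Hence $q\ge0.96$ on $L=D-D$, and (1) gives $|L|\le d/0.96<\frac32|D|$.

Freiman's classical argument shows that $L$ is a subgroup. Let $x=u-u'$ with $u,u'\in D$. Both $D-u$ and $D-u'$ lie in $L$, so $|D\cap(D+x)|>|D|/2$. Thus $D+x$ meets $D+y$ for all $x,y\in L$, which gives $x-y\in L$.

For $x\in L$, the vector $W_x\psi$ is within $0.21$ of a unimodular multiple of $\psi$. So $|[x,y]-1|\le0.84$ for $x,y\in L$. A character that stays this close to $1$ is trivial, so $L\subseteq L^\perp$. Since $|L||L^\perp|=d^2$, it follows that $|L|$ divides $d$. Hence $|L|=d$.

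Let $(\phi_i)$ be a joint orthonormal eigenbasis of the $W_x$, $x\in L$. Its elements are stabilizer states. The $d$ operators $W_x/\sqrt d$, $x\in L$, form an orthonormal basis of the diagonal matrices. Therefore
$$\max_i|\langle\phi_i,\psi\rangle|^2\ge\sum_i|\langle\phi_i,\psi\rangle|^4=\frac1d\sum_Lq\ge1-100\gamma.\qquad∎$$

We now adapt the test of [2] to $A$. Let $m$ be the largest odd divisor of $d$, so that $r=2+m^2$ is coprime to $d$. Put
$$U_x=(W_x\otimes W_x^*)^{\otimes2}\otimes W_{mx}\otimes W_{mx}^*,\qquad R=\frac1d\sum_xU_x .$$
Then $U_xU_y=[x,y]^rU_{x+y}$. It follows that $R^*=R$ and $R^2=d^{-2}\sum_zU_z\sum_x[x,rz]=I$. Also
$$\langle\psi^{\otimes6},R\psi^{\otimes6}\rangle=\frac1d\sum_xq(x)^2q(mx)\le\frac1d\sum_xq(x)^2,\tag{2}$$
and the left side is $1$ for stabilizer states.

By Lemma 7, the test $(I+R)/2$ rejects a state of stabilizer fidelity at most $1-\varepsilon^2$ with probability at least $\varepsilon^2/2000$. Repeating it gives the tester used in Corollary 4.

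## 4. Qubits: proofs of Theorems 1 and 2

Let $H=(\mathbb C^2)^{\otimes n}$, and identify $H^{\otimes k}$ with $(\mathbb C^{\mathbb F_2^k})^{\otimes n}$. Following [2], let $O_k$ be the group of invertible linear maps of $\mathbb F_2^k$ that preserve the Hamming weight $|x|$ modulo 4. It acts by
$$\pi(g)|x_1,\dots,x_n\rangle=|gx_1,\dots,gx_n\rangle .$$
Let $V_k$ be the fixed space and $\Pi_k$ the projection onto it. Put $V_0=\mathbb C$. We use four elementary facts.

**(a)** The group $O_k$ preserves the dot product, because $|x+y|=|x|+|y|-2|x\wedge y|$. It fixes the all-ones vector $\mathbf 1$, because $x\cdot x=x\cdot\mathbf 1$. It contains the involution $T_zx=x+(x\cdot z)z$ whenever $|z|\equiv2\pmod4$.

**(b)** The group $O_k$ contains the coordinate permutations and $O_j\times O_{k-j}$. So $V_k\subseteq\operatorname{Sym}^k(H)$ and $V_k\subseteq V_j\otimes V_{k-j}$.

**(c)** Every stabilizer state $\phi$ has $\phi^{\otimes k}\in V_k$. Indeed, $\pi(g)$ fixes $|0\rangle$ and commutes with the $k$-th tensor powers of the CNOT, phase and Hadamard gates. This follows, respectively, from linearity, preservation of weight modulo 4, and preservation of the dot product.

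**(d)** For $k=6$, $\pi(T_{\mathbf 1})$ is the operator $R$ of Section 3. Indeed, with $X,Y,Z$ the Pauli matrices, $R$ is the $n$-th tensor power of
$$\tfrac12(I+X^{\otimes6}+Y^{\otimes6}+Z^{\otimes6})=\tfrac12(I+Z^{\otimes6})+\tfrac12X^{\otimes6}(I-Z^{\otimes6}).$$

Label the factors of $H^{\otimes(k+1)}$ by $0,\dots,k$. Let $E=I\otimes\Pi_k$, and let $\Sigma$ swap factors $0$ and $1$.

**Lemma 8.** For $k\ge1$, we have $\|E\Sigma E-\Pi_{k+1}\|\le\eta_k:=6\cdot2^{-k/2}$.

*Proof.* The operator equals $(E-\Pi_{k+1})\Sigma(E-\Pi_{k+1})$. So it suffices to show $|\langle v,\Sigma v\rangle|\le\eta_k$ for unit vectors $v$ with $Ev=v$ and $\Pi_{k+1}v=0$. This is trivial for $k\le5$, so let $k\ge6$.

For $r\ge2$ put
$$\Omega_r=\{w\in\mathbb F_2^r:\ |w|\equiv1\ (\mathrm{mod}\ 4),\ w\ne\mathbf 1\}.$$
This set is a single $O_r$-orbit. It is invariant by (a). If $w\in\Omega_r$ and $w_i=0$, then $T_{w+e_i}e_i=w$, and permutations act transitively on the basis vectors $e_i$.

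The stabilizer of $e_0$ in $O_{k+1}$ preserves $e_0^\perp$, so it equals $O_k$ and fixes $v$. We may therefore define unit vectors $v_w=\pi(g)v$ for $w=ge_0\in\Omega_{k+1}$. Their average is $\Pi_{k+1}v=0$.

Join $w,w'\in\Omega_{k+1}$ if $w\cdot w'=0$ and $w+w'\ne\mathbf 1$. This graph is $O_{k+1}$-invariant. The neighbours of $e_0$ are the vectors $(0,y)$ with $y\in\Omega_k$, and they form one $O_k$-orbit. So the degree is $|\Omega_k|$, and every ordered edge has the form $(ge_0,ge_1)$. Consequently $\langle v_w,v_{w'}\rangle=\langle v,\Sigma v\rangle$ on every edge.

The adjacency matrix has entries
$$\tfrac12+\tfrac12(-1)^{w\cdot w'}-1_{\{w+w'=\mathbf 1\}}.$$
Sum these against $\langle v_w,v_{w'}\rangle$. The constant term contributes zero. The sign matrix is a submatrix of a Hadamard matrix, so it has norm at most $2^{(k+1)/2}$. The last matrix has norm at most $1$. Hence
$$|\langle v,\Sigma v\rangle|\le\frac{2^{(k-1)/2}+1}{|\Omega_k|}.$$
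Counting with fourth roots of unity gives $|\Omega_k|\ge2^{k-2}-2^{k/2-1}-1$. For $k\ge6$, the numerator is at most $2^{k/2}$ and the denominator is at least $\frac{11}{64}2^k$. ∎

Fix $\rho$, and define the relaxations
$$\mu_k=\|\Pi_k(\rho\otimes I)\Pi_k\|.\tag{3}$$

**Lemma 9.** For $k\ge1$, we have $p_{k+1}\le(\mu_k+\eta_k)p_k$ and $\mu_k\le\mu_{k+1}+\eta_k$.

*Proof.* Write $\rho=\sum_ir_iP_{u_i}$ with the $u_i$ orthonormal. We use the shift operators of the subproduct system $(V_k)$, as in [17]:
$$S_i:V_k\to V_{k+1},\qquad S_iv=\Pi_{k+1}(u_i\otimes v).$$
By (b), $S_i^*$ is contraction of one factor with $u_i$. These contractions commute, so the $S_i$ commute.

On $V_k$ we have
$$S_i^*S_j-S_jS_i^*=(\langle u_i|\otimes I)(\Pi_{k+1}-E\Sigma E)(|u_j\rangle\otimes I).$$
By Lemma 8, this commutator has norm at most $\eta_k$.

Put $M=\sum_ir_iS_iS_i^*$. On $V_k$ it equals $\Pi_k(\rho\otimes I)\Pi_k$. The operator $\operatorname{tr}_0[(\rho\otimes I)\Pi_{k+1}]$ is supported on $V_k$, where it equals $\sum_ir_iS_i^*S_i$. It is therefore at most $(\mu_k+\eta_k)\Pi_k$. Taking the trace against $\rho^{\otimes k}$ proves the first inequality.

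For the second, take a unit vector $v\in V_k$ with $Mv=\mu_kv$. The commutator bound gives $\sum_ir_i\|S_iv\|^2\ge\mu_k-\eta_k$. Choose $j$ with $\|S_jv\|^2\ge\mu_k-\eta_k$. Since the $S_i$ commute,
$$(M-\mu_k)S_jv=\sum_ir_iS_i\,(S_i^*S_j-S_jS_i^*)v .$$
The row operator $(\sqrt{r_i}S_i)_i$ into $V_{k+1}$ has norm $\sqrt{\mu_{k+1}}$. So the right side has norm at most $\eta_k\sqrt{\mu_{k+1}}$.

If $\mu_{k+1}<\mu_k-\eta_k$, the left side has norm at least
$$(\mu_k-\mu_{k+1})\sqrt{\mu_k-\eta_k}>\eta_k\sqrt{\mu_{k+1}},$$
a contradiction. ∎

**Lemma 10.** For fixed $n$ and $\rho$, we have $\limsup_k\mu_k\le F(\rho)$.

*Proof.* We use the finite quantum de Finetti theorem [18]. It says that the six-factor marginal of a unit vector in $\operatorname{Sym}^k(H)$ is within $O(\dim H/k)$, in trace norm, of $\int P_\psi^{\otimes6}\,d\nu_k(\psi)$ for some probability measure $\nu_k$ on unit vectors.

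Apply this to maximizers in (3). Pass to a subsequence along which $\mu_k$ tends to its limit superior and $\nu_k$ converges weakly to some $\nu$. By (b) and (d),
$$\int\langle\psi^{\otimes6},R\psi^{\otimes6}\rangle\,d\nu=1.$$
By (1), (2) and the equality case of Lemma 7, $\nu$ is supported on stabilizer states. Thus $\limsup\mu_k=\int\langle\psi,\rho\psi\rangle\,d\nu\le F(\rho)$. ∎

**Proof of Theorem 2.** The lower bound follows from (c). Lemmas 9 and 10 give
$$\mu_k\le F(\rho)+\sum_{j\ge k}\eta_j\le F(\rho)+21\cdot2^{-k/2}.$$
The dimension-dependent rate in Lemma 10 plays no role here. Hence $p_{k+1}\le(F(\rho)+27\cdot2^{-k/2})p_k$, and $p_1=1$. ∎

**Proof of Theorem 1.** Let $c=(a+3b)/4\ge3b/4$. If $F(\rho)\le a$, Theorem 2 gives $p_k\le e^\kappa c^k$ for all $k$, with
$$\kappa=\sum_{j\ge0}\log\big(1+27\cdot2^{-j/2}/c\big)=O(\log^2(2/b)).$$
Lemma 5 gives the tester. Since $b\log^2(2/b)$ is bounded on $(0,1]$, Lemma 6 gives the estimator.

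For the lower bound, consider $(\cos\theta|0\rangle+\sin\theta|1\rangle)\otimes|0\rangle^{\otimes(n-1)}$ with $\pi/16\le\theta\le\pi/8$. Contracting a stabilizer state with $\langle0|^{\otimes(n-1)}$ gives a one-qubit stabilizer state times a scalar of modulus at most $1$. So our state has stabilizer fidelity $\cos^2\theta$.

Two such angles that differ by $6\varepsilon$ give fidelities more than $2\varepsilon$ apart, so an estimator distinguishes the two states. By Helstrom's bound, doing so with $t$ copies requires $\cos^{2t}(6\varepsilon)\le4\delta(1-\delta)$. Hence $t=\Omega(\varepsilon^{-2}\log(1/\delta))$. ∎

**Gate count.** The accepting operator of Lemma 5 is the image under $\pi$ of an element of the group algebra of $O_t$ that does not depend on $n$. The isometry
$$v\mapsto|O_t|^{-1/2}\sum_g|g\rangle\otimes\pi(g)v$$
intertwines $\pi$ with the right regular representation on the first register. It is implemented by preparing that register and applying one fixed controlled gate $n$ times. A measurement of the first register, independent of $n$, completes the test.

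## 5. A Gaussian inequality for symmetric states

In this section $H$ is finite-dimensional, and $g,g'$ are independent Gaussian vectors in $H$ with density proportional to $e^{-\|z\|^2}$. Then $\mathbb E P_g^{\otimes r}$ is $r!$ times the projection onto $\operatorname{Sym}^r(H)$. We use two standard inequalities.

- **Hypercontractivity** [19]. For a Hilbert-space-valued holomorphic polynomial $f$ and $q\ge2$, we have $\|f(g)\|_{L^q}\le\|f(\sqrt{q-1}\,g)\|_{L^2}$.
- **Concentration** [20]. For a closed set $G$, we have $\mathbb E\,e^{\operatorname{dist}(g,G)^2/2}\le1/\Pr(g\in G)$.

For $X\ge0$ supported on $\operatorname{Sym}^j(H)$, put $X(z)=\langle z^{\otimes j},Xz^{\otimes j}\rangle$. Expanding the tensor power gives
$$X^{(t)}(z):=\mathbb E X(z+\sqrt t\,g)=\sum_{i=0}^j\binom ji^2i!\,t^i\,(\operatorname{tr}_{[i]}X)(z),\tag{4}$$
where $\operatorname{tr}_{[i]}$ traces out $i$ factors. All terms are nonnegative.

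For a positive operator $\omega$ on $\operatorname{Sym}^N(H)$, write $\omega[X]=\operatorname{tr}(\omega(X\otimes I))$.

The next lemma is related to Latała's moment estimates for Gaussian chaos [21]. Its change of measure follows the PAC-Bayesian approach of Aden-Ali [22].

**Lemma 11.** If $\omega$ is a state on $\operatorname{Sym}^N(H)$ and $1\le j\le N/2$, then
$$\omega[X]\le30\max_{\|z\|^2\le16j}X^{(24/\sqrt N)}(z).$$

*Proof.* We may assume $X\ne0$ and $\omega=P_u$. Put $p=N+1$ and $f(z)=\langle u,z^{\otimes N}\rangle$. For $\xi\in\operatorname{Sym}^j(H)$ and a unit vector $y\in\operatorname{Sym}^{N-j}(H)$,
$$N!\,\langle\xi\otimes y,u\rangle=\mathbb E\big[\langle\xi,g^{\otimes j}\rangle\langle y,g^{\otimes(N-j)}\rangle\overline{f(g)}\big].$$
Apply Cauchy–Schwarz, maximize over $y$, and sum over a decomposition $X=\sum P_\xi$. This gives the first inequality in
$$\omega[X]\le\frac{(N-j)!}{N!^2}\,\mathbb E\big[X(g)|f(g)|^2\big]\le e^2(2/N)^j\|X(g)\|_{L^p}.\tag{5}$$
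The second uses Hölder's inequality and the hypercontractive bound $\|f(g)\|_{L^{2+2/N}}^2\le(1+2/N)^NN!$.

Put $t=\sqrt{8p}$ and $K(y,z)=X(y+z)/X^{(2t)}(y)$. Since $X(z)=\|X^{1/2}z^{\otimes j}\|^2$, hypercontractivity gives $\mathbb EK(y,g)^t\le1$ for every $y$. By Fubini and Markov, the closed set
$$G=\{z:\ \mathbb EK(\sqrt t\,g',z)^t\le2\}$$
has Gaussian measure at least $1/2$.

Fix $z\in G$ and $x\in H$, and let $y=x+\sqrt t\,g'$. The mean value property of holomorphic polynomials and Cauchy–Schwarz give
$$X(x+z)\le\big(\mathbb E\sqrt{X(y+z)}\big)^2\le X^{(3t)}(x)\,\mathbb EK(y,z).$$
The density of $y$ with respect to the law of $\sqrt t\,g'$ has $L^{t/(t-1)}$ norm
$$e^{\|x\|^2/(t(t-1))}\le e^{\|x\|^2/(4p)}.$$
By Hölder's inequality, $\mathbb EK(y,z)\le2e^{\|x\|^2/(4p)}$.

Let $B=\max_{\|x\|^2\le4jp}X^{(3t)}(x)$. By (4), for every $x$,
$$X^{(3t)}(x)\le B\max\big(1,\|x\|^2/(4jp)\big)^j\le Be^{\|x\|^2/(4p)}.$$
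Combining these bounds, $X(w)\le2Be^{\operatorname{dist}(w,G)^2/(2p)}$ for all $w\in H$. Concentration now gives $\|X(g)\|_{L^p}\le4B$.

Insert this in (5). The lemma follows from the scaling identity $(2/N)^jX^{(3t)}(x)=X^{(6t/N)}(\sqrt{2/N}\,x)$, together with $p\le2N$ and $4e^2<30$. ∎

## 6. Proof of Theorem 3

From now on, $V_k$ is the closed span of $\{\phi^{\otimes k}:\phi\in\mathcal C\}$, and $\Pi_k$ is its projection. Again $V_k\subseteq\operatorname{Sym}^k(H)$ and $V_k\subseteq V_j\otimes V_{k-j}$.

**Lemma 12.** Let $\tau\ge0$ be an operator on $\operatorname{Sym}^N(H)$ with trace at most $1$. Let $0\le A\le I$, and put $a_l=\tau[A^{\otimes l}]$. For $1\le l<N$:

1. if $\operatorname{tr}\tau=1$, then $a_l\ge(a_1-l/N)_+^l$;
2. for every $c\ge0$, we have $a_{l+1}\ge c\,\big(a_l-(c+l/N)^l\big)$.

*Proof.* Measure $\{A,I-A\}$ on each factor, and let $Z$ count the outcomes $A$. Then $a_l$ is the integral of $f_l=\binom Zl/\binom Nl$ against the outcome measure. We have $((Z-l)/N)_+^l\le f_l\le(Z/N)^l$.

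Jensen's inequality gives the first claim. For the second, $f_{l+1}\ge cf_l$ when $Z\ge cN+l$, and $f_l\le(c+l/N)^l$ otherwise. ∎

The next proposition uses reweighting, as in Barak, Kothari and Steurer [23], and rounding to a maximizer, as in Jeronimo, Wu and Xu [24].

**Proposition 13.** There is an absolute constant $C\ge1$ with the following property. Let $\dim H<\infty$, $0<\alpha\le1/6$ and $k\ge C(s/\alpha)^4$. Let $\rho\ge0$ have trace at most $1$, let $v\in V_k$ be a unit vector, and put $\mu=P_v[\rho]$. Then some unit vector $\phi\in H$ satisfies
$$\langle\phi,\rho\phi\rangle\ge\mu-6\alpha,\qquad\|\Pi_s\phi^{\otimes s}\|^2>\tfrac12 .$$

*Proof.* Assume $\mu\ge6\alpha$, since otherwise any $\phi\in\mathcal C$ works. Set $C_0=10^5$ and
$$\Lambda=\frac2\alpha,\qquad m_0=\lceil C_0s^2\Lambda\rceil,\qquad M=\lceil m_0\log_2\Lambda\rceil,\qquad l=\Big\lceil\frac{M+1}\alpha\log\frac1\alpha\Big\rceil .$$
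Then $l+M=O(s^2\alpha^{-2}\log^2(1/\alpha))$. So a large enough $C$ ensures
$$k\ge2(l+M)/\alpha,\qquad\sqrt{k/2}\ge C_0s^2\Lambda^2.\tag{6}$$

**Step 1: reweighting.** By Lemma 12(1), $w:=P_v[\rho^{\otimes l}]\ge(\mu-\alpha)^l$. Define
$$\omega=w^{-1}\operatorname{tr}_{[l]}\big((\rho^{\otimes l}\otimes I)P_v\big),$$
tracing out the first $l$ factors. This is a state supported on $V_{k-l}$.

We claim that if $0\le Y\le I$ acts on $r\le M$ factors, then
$$\omega[Y]\ge\alpha^M\quad\Longrightarrow\quad\omega[\rho\otimes Y]\ge(\mu-4\alpha)\,\omega[Y].\tag{7}$$
Apply Lemma 12(2) to $\tau=\operatorname{tr}_{[r]}((Y\otimes I)P_v)$, with $A=\rho$ and $c=\mu-3\alpha$. Here $a_l=w\,\omega[Y]$ and $a_{l+1}=w\,\omega[\rho\otimes Y]$. Also $l/(k-r)\le\alpha$ by (6). The subtracted term is thus at most
$$(\mu-2\alpha)^l\le(\mu-\alpha)^le^{-\alpha l}\le w\,\alpha^{M+1}\le\alpha a_l .$$
This proves (7).

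Taking $Y=I$ gives $\omega[\rho]\ge2\alpha$. Since $\operatorname{tr}\rho\le1$, some unit vector $x$ has $\omega[P_x]\ge2\alpha$. By Lemma 12(1) and (6), $\omega[P_x^{\otimes M}]\ge\alpha^M$.

**Step 2: choosing $\phi$.** Put $h_r=\max_{\|x\|=1}\omega[P_x^{\otimes r}]$. Then $1=h_0\ge h_1\ge\dots\ge h_M\ge\alpha^M$. Choose $m\in\{0,\dots,M\}$ maximizing $\Lambda^mh_m$, and let $\phi$ attain $h_m$. Since $\Lambda^m\ge\Lambda^Mh_M\ge2^M$, we have
$$m\ge m_0,\qquad h_{m-i}\le\Lambda^ih_m\quad(0\le i\le m).\tag{8}$$

For a unit vector $u\perp\phi$ and $1\le j\le r\le M$,
$$\omega[P_u^{\otimes j}\otimes P_\phi^{\otimes(r-j)}]\le(ej/r)^jh_r.\tag{9}$$
To see this, average the inequality $\omega[P_x^{\otimes r}]\le\|x\|^{2r}h_r$ over $x=\phi+\zeta\sqrt{j/r}\,u$, with $\zeta$ uniform on the unit circle. The cross terms vanish. So $\binom rj^2(j/r)^j$ times the left side of (9) is at most $e^jh_r$. Now use $\binom rj\ge(r/j)^j$.

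Let $\omega_m$ be the $m$-factor marginal of $\omega$, and let $Q=I-P_\phi$. For $1\le j\le s$, define
$$\Gamma_j=h_m^{-1}\big(I\otimes\langle\phi^{\otimes(m-j)}|\big)\,\omega_m\,\big(I\otimes|\phi^{\otimes(m-j)}\rangle\big),\qquad X_j=Q^{\otimes j}\Gamma_jQ^{\otimes j}.$$
The positive operator $\Gamma_j$ is supported on $V_j$. It satisfies $\langle\phi^{\otimes j},\Gamma_j\phi^{\otimes j}\rangle=1$ and, by (8), $1\le\operatorname{tr}\Gamma_j\le\Lambda^j$.

**Step 3: the overlap with $\rho$.** Stationarity of the maximizer $\phi$ gives $\Gamma_1\phi=\phi$. By (9), $\|X_1\|\le e/m\le\alpha$. Hence $\Gamma_1\le P_\phi+\alpha I$. Applying (7) with $Y=P_\phi^{\otimes(m-1)}$ gives
$$\langle\phi,\rho\phi\rangle+\alpha\ge\operatorname{tr}(\rho\Gamma_1)\ge(\mu-4\alpha)\operatorname{tr}\Gamma_1\ge\mu-4\alpha .$$

**Step 4: bounding $X_j$.** Let $0\le i\le j\le s$. Replace $Q$ by $I$ on the traced factors, and use (9) with $r=m-i\ge m/2$, followed by (8). This gives
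$$(\operatorname{tr}_{[i]}X_j)(z)\le h_m^{-1}\,\omega[P_{Qz}^{\otimes(j-i)}\otimes P_\phi^{\otimes(m-j)}]\le\Lambda^i\big(2ej\|z\|^2/m\big)^{j-i}.$$
For $i=j$, only (8) is needed. By (4) and $\binom ji\,i!\le j^i$,
$$X_j^{(t)}(z)\le\big(jt\Lambda+2ej\|z\|^2/m\big)^j.$$

The state $\Gamma_j/\operatorname{tr}\Gamma_j$ is a marginal of the state obtained from $\omega$ by conditioning $m-j$ factors on $\phi$. That state lies on $\operatorname{Sym}^N(H)$ with $N=k-l-m+j\ge k/2$. Lemma 11, (6) and (8) therefore give
$$\|X_j\|^2\le\operatorname{tr}X_j^2=\operatorname{tr}(X_j\Gamma_j)\le30\,\Lambda^j\Big(\frac{24j\Lambda}{\sqrt N}+\frac{32ej^2}m\Big)^j\le30\Big(\frac{121j^2}{C_0s^2}\Big)^j .$$
Using $\binom sj\le(es/j)^j$, we obtain
$$\binom sj\|X_j\|\le6\big(11e/\sqrt{C_0}\big)^j\le6\cdot10^{-j}.$$

**Step 5: the overlap with $V_s$.** The vector $y=\Gamma_s\phi^{\otimes s}$ lies in $V_s$, and $\langle\phi^{\otimes s},y\rangle=1$. Expand $I=(P_\phi+Q)^{\otimes s}$ and apply Cauchy–Schwarz for the positive operators $\Gamma_j$:
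$$\|y\|^2=1+\sum_{j=1}^s\binom sj\|Q^{\otimes j}\Gamma_j\phi^{\otimes j}\|^2\le1+\sum_{j=1}^s\binom sj\|X_j\|<2.$$
Therefore $\|\Pi_s\phi^{\otimes s}\|^2\ge\|y\|^{-2}>1/2$. ∎

**Proof of Theorem 3.** Let $T$ be the tester. It fixes $V_s$ pointwise, so $T\ge\Pi_s$. Put $\alpha=\varepsilon/24$ and $k_0=\lceil C(s/\alpha)^4\rceil$, and define $\mu_k$ by (3). We claim that
$$\mu_k\le F_{\mathcal C}(\rho)+\tfrac54\varepsilon\qquad(k\ge k_0).\tag{10}$$

By density, it suffices to bound $P_v[\rho]$ when the unit vector $v$ is a finite combination of vectors $\phi_i^{\otimes k}$ with $\phi_i\in\mathcal C$. Apply Proposition 13 to the finite class $\{\phi_i\}$, in its span, with $\rho$ compressed to that span.

The resulting $\phi$ passes $T$ with probability greater than $1/2$. So some $\phi'\in\mathcal C$ has $\|P_\phi-P_{\phi'}\|<\varepsilon$. Then $\langle\phi',\rho\phi'\rangle\ge P_v[\rho]-6\alpha-\varepsilon$, which proves (10).

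Let $E=I\otimes\Pi_k$ as before, and let $\Pi^{\rm sym}$ project onto $\operatorname{Sym}^{k+1}(H)$. Then
$$\Pi_{k+1}\le E\,\Pi^{\rm sym}E=\frac{E+kE\Sigma E}{k+1}.$$
Also $\operatorname{tr}_0[(\rho\otimes I)E\Sigma E]=\Pi_k(\rho\otimes I)\Pi_k$. For $k\ge k_0$ we therefore get
$$p_{k+1}\le\Big(\mu_k+\frac1{k+1}\Big)p_k\le\big(F_{\mathcal C}(\rho)+\tfrac32\varepsilon\big)p_k .$$

Suppose $b-a\ge2\varepsilon$, and put $c=(a+3b)/4\ge a+\frac32\varepsilon$. If $F_{\mathcal C}(\rho)\le a$, then $p_k\le c^{k-k_0}$ for all $k$. So Lemma 5 applies with $\kappa=k_0\log(2/b)$. Since $b\log(2/b)$ is bounded, it gives a tolerant tester with $O((b-a)^{-2}(k_0+\log(1/\delta)))$ copies.

Lemma 6, with $\gamma=2\varepsilon$ and $K=k_0=O(s^4\varepsilon^{-4})$, completes the proof. ∎
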